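# Dominated harmonic maps and uniqueness of toric gravitational instantons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a domination theorem for the infinite energy harmonic map attached to a complete toric Ricci-flat 4-manifold: it is a 1-Lipschitz map of the hyperbolic plane. No condition at infinity is assumed.

We apply this to the uniqueness problem for gravitational instantons. Outside the Gibbons–Hawking family, a complete invariant Ricci-flat metric on a toric 4-manifold with finitely many fixed points is determined up to scale by the torus action and its space of bounded Killing fields. This proves the uniqueness conjectured by Li and Sun for their asymptotically flat instantons, for every second Betti number. We also obtain a finiteness theorem for each number of fixed points.

## 1. Introduction

Harmonic maps of infinite energy are a basic tool in the study of Ricci-flat 4-manifolds with torus symmetry. The shape of the orbits defines a map to the hyperbolic plane $\mathbb H$, and the Einstein equations make this map harmonic. In this paper we show that completeness forces the map to be a contraction, and we use this to prove uniqueness of the metrics.

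Let $T$ be the 2-torus and $\mathfrak t$ its Lie algebra. A *toric manifold* is a simply connected 4-manifold $M$ with an effective $T$-action that has a fixed point. A *toric instanton* is a complete invariant Ricci-flat metric on a toric manifold with finitely many fixed points. We impose no curvature decay, so the usual ALE, ALF and asymptotically flat (AF) toric instantons are all included.

The fixed points are joined by a chain of invariant spheres. Once the areas of these spheres and the asymptotics are prescribed, there is at most one instanton [KL1, KL2]. For most choices of areas the corresponding metric has cone singularities. The difficult question is whether two different choices can both give smooth metrics.

### 1.1. Statement of main results

Let $G$ be the Gram matrix of the Killing fields in $\mathfrak t$, put $\rho=\sqrt{\det G}$, and let $\tau\in\mathbb H$ be the conformal class of $G$. The function $\rho$ is harmonic on $M/T$. Let $z$ be a harmonic conjugate and put $\zeta=z+i\rho$.

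**Theorem 1.1.** *For a complete invariant Ricci-flat metric on a toric manifold, $\zeta$ is a homeomorphism from $M/T$ onto the closed upper half-plane, and is conformal in the interior. In this coordinate, $\tau:\mathbb H\to\mathbb H$ is $1$-Lipschitz for the hyperbolic metrics.*

Write $\mathfrak k(g)\subset\mathfrak t$ for the space of Killing fields of bounded length. It vanishes for an ALE metric and is a line for an ALF or AF metric. In the AF case this line is the *twist* at infinity. The next theorem is our main result.

**Theorem 1.2.** *Let $g,g'$ be toric instantons on the same toric manifold, and suppose $g$ is not a Gibbons–Hawking metric. If $\mathfrak k(g)=\mathfrak k(g')$, or if $\mathfrak k(g)=0$, then $g'$ is equivariantly isometric to a constant multiple of $g$.*

The exception is necessary, because the centres of a Gibbons–Hawking metric [GH] move freely along the axis.

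An instanton with $N$ fixed points has $N+1$ isotropy circles, listed along the boundary of $M/T$. Their primitive generators $v_0,\dots,v_N\in\mathfrak t$ are the *rod vectors*.

**Theorem 1.3.** *Let $g$ be a toric instanton with $N$ fixed points that is not Gibbons–Hawking. Then*
$$|\det(v_i,v_j)|<j-i\qquad\text{whenever } j\ge i+2.$$
*Hence, up to signs and $\mathrm{GL}_2(\mathbb Z)$, at most $3^{N-1}$ sequences of rod vectors occur. Up to scale and isometry, a sequence with $v_0\neq\pm v_N$ carries at most two such instantons, and a sequence with $v_0=\pm v_N$ carries at most one for each twist.*

The torus action is part of the data in Theorem 1.2. We do not decide which sequences are realized, and in particular we do not settle whether every toric ALE instanton is hyperkähler.

### 1.2. Toric gravitational instantons

The Kerr and Chen–Teo [CT] instantons are Hermitian, and Biquard and Gauduchon classified the toric Hermitian ALF instantons [BG]. Li and Sun [LS1] used harmonic maps to construct AF instantons on toric manifolds $X_n$ of arbitrary second Betti number $n$. They conjectured uniqueness up to scale for a given twist.

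Andersson, Dahl and Nilsson [ADN2] classified the toric instantons with four fixed points, and so confirmed the conjecture for $X_3$. They combine polynomial equations for soliton data with a convexity principle adapted from Aksteiner. This is the closest earlier result known to us. Theorem 1.2 covers every $X_n$, and every other toric manifold with finitely many fixed points.

### 1.3. Outline of paper and strategy of proof

Section 2 recalls the field equations. Section 3 proves Theorem 1.1 by the method of Sagman [S, Section 3], which extends work of Deroin and Tholozan [DT] to infinite energy. There, the Bochner formula and a maximum principle on a complete manifold bound the holomorphic and anti-holomorphic energies of a harmonic map by the holomorphic energy of an extremal map. Here the extremal maps are those of Gibbons and Hawking. Our Bochner formula degenerates where the two energies agree. We recover the missing positivity from the Hopf differential, which determines the complete metric $g$.

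In Section 4 the sharp Lipschitz constant makes certain subharmonic functions monotone, and this determines $\tau$ at infinity. As in [S], we then identify a harmonic map through its distance to a model. The models are built in Section 5.

In Section 6 we select the model by minimizing a function of Kempf–Ness type [KN] on a space of matrices. The areas of the spheres enter this function linearly, and smoothness forces their coefficients to vanish at the minimum. Two instantons therefore share a minimizer, which gives Theorem 1.2. Section 7 proves Theorem 1.3.

### 1.4. Other recent work

Our models are multi-solitons, and determinant formulas for these go back to [BZ, N]. Soliton and twistor descriptions of instantons with prescribed asymptotics appear in [ADN1, DMT], and new ALF examples in [J, DMT]. Li and Sun [LS2, Theorem A.4] determine the asymptotic types of proper toric conical instantons. Proposition 4.2 is a result of that kind, derived from Theorem 1.1.

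## 2. Toric Ricci-flat metrics

### 2.1. The orbit space

We recall standard facts; see [OR, H, KL1]. By the slice theorem, $\Sigma=M/T$ is a surface with corners. Its edges, called *rods*, have circle isotropy, and its corners are the fixed points. Orbifold covers of $\Sigma$ pull back to covers of $M$. So $\Sigma$ is simply connected and the action is free over its interior. Adjacent rod vectors form a basis of the lattice, and we normalize $\det$ so that the lattice has covolume one.

For a Ricci-flat metric, the obstructions to integrability of the distribution orthogonal to the orbits are constant, and they vanish at a fixed point. Thus $g=g_\Sigma+G$ over the interior of $\Sigma$, and the horizontal sections are totally geodesic. In a unimodular basis of $\mathfrak t$,
$$G(v,v)=\rho\,\frac{|p\tau-q|^2}{y},\qquad v=(p,q),\quad y=\operatorname{Im}\tau .$$
We associate to $v$ the ideal point $[v]=q/p$ and the Busemann function $\beta_v(\tau)=\log(|p\tau-q|^2/y)$.

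### 2.2. The field equations

The harmonic function $\rho$ has isolated critical points in the interior. Away from them $g_\Sigma=e^{2\mu}|d\zeta|^2$, and the Einstein equations read
$$\tau_{\zeta\bar\zeta}=\frac{\tau_\zeta\tau_{\bar\zeta}}{iy}+\frac{\tau_\zeta-\tau_{\bar\zeta}}{4i\rho},\tag{2.1}$$
$$2\mu_{\bar\zeta}=\frac1{4i\rho}+\frac{\rho\,\overline{\tau_\zeta}\,\tau_{\bar\zeta}}{iy^2}.\tag{2.2}$$
Regard $(\rho,z)$ as cylindrical coordinates on $\mathbb R^3$. Then (2.1) says that $\tau$ is an axisymmetric harmonic map, and (2.2) recovers $\mu$ from its Hopf differential.

Let $\sigma=|d\zeta|^2/\rho^2$. We normalize the holomorphic and anti-holomorphic energies as
$$H=4\rho^2|\tau_\zeta|^2/y^2,\qquad L=4\rho^2|\tau_{\bar\zeta}|^2/y^2 .$$
The operator norm of $d\tau$ with respect to $\sigma$ is $(\sqrt H+\sqrt L)/2$. The equations imply
$$\Delta_\sigma(2\mu)=\tfrac14(2-H-L).\tag{2.3}$$
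The substitution $\tau\mapsto-\bar\tau$ preserves the equations and exchanges $H$ and $L$.

In equivariant normal coordinates near a singular orbit, $\rho$ is a smooth positive multiple of the normal radius. At a fixed point it is such a multiple of the product of the two radii. Hence $|\nabla\rho|$ is locally bounded, and
$$\eta:=|\nabla\log\rho|^2=\rho^{-2}e^{-2\mu}$$
tends to infinity at the singular orbits. Near an interior point of a rod with vector $v$,
$$G\ \text{ and }\ \rho^{-2}G(v,v)\ \text{ are bounded},\tag{2.4}$$
and the absence of a cone singularity gives
$$\rho^{-2}e^{-2\mu}G(v,v)\to1 .\tag{2.5}$$

## 3. An energy estimate

### 3.1. The Bochner formula

Put $D=2i\rho\,\partial_\zeta=\rho(\partial_\rho+i\partial_z)$. Where $H>0$, put $\nu=\tau_{\bar\zeta}/\tau_\zeta$, so that $|\nu|^2=L/H$.

**Lemma 3.1.** $\ \Delta_\sigma\log H=\frac12(1-|\nu|^2)(H-1)-\operatorname{Re}(\nu D\log H)$.

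*Proof.* Equation (2.1) gives
$$(\log H)_\zeta=\frac{\tau_{\zeta\zeta}}{\tau_\zeta}-\frac{\tau_\zeta}{iy}+\frac{3+\bar\nu}{4i\rho},\qquad 
\nu_\zeta=-\nu(\log H)_\zeta+\frac{1+2\nu+|\nu|^2}{4i\rho}.$$
Differentiating the first identity and using (2.1) again,
$$(\log H)_{\zeta\bar\zeta}=\frac{H-L}{8\rho^2}+\Big(\frac{1-\nu}{4i\rho}\Big)_\zeta+\Big(\frac{3+\bar\nu}{4i\rho}\Big)_{\bar\zeta}.$$
Insert the second identity and its conjugate, and multiply by $4\rho^2$. ∎

**Lemma 3.2.** *Let $\psi=\log\big(\eta(H-1)^2/H\big)$. At points where $H>1$ and $H\ge L$,*
$$\Delta_g\psi\ge\tfrac1{16}e^\psi-50|\nabla\psi|_g^2 .$$

*Proof.* Set $F=\log((H-1)^2/H)$, $\alpha=2H^2/(H+1)^2$ and $X=D\psi+\frac32$. Lemma 3.1 and the chain rule give
$$\Delta_\sigma F=\tfrac12(1-|\nu|^2)(H+1)-\operatorname{Re}(\nu DF)-\frac\alpha H|DF|^2 .$$
By (2.2), $D(2\mu)=-\frac12-\frac12H\bar\nu$, so $DF=X-\frac12H\bar\nu$. Using (2.3), $|\nu|\le1$ and $\alpha\le H/2$, we obtain
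$$\Delta_\sigma\psi\ge\tfrac34H+\tfrac32+(\alpha-1)\big(\operatorname{Re}(\nu X)-\tfrac14L\big)-\tfrac12|X|^2 .$$

Put $x=|D\psi|$, and note that $-\frac12\le\alpha-1\le\min(1,H/4)$. The third term is at least $-x-\frac34$ when $\alpha\le1$, and at least $-x-\frac58H$ when $\alpha\ge1$. In both cases
$$\Delta_\sigma\psi\ge\tfrac18H-\tfrac52x-\tfrac12x^2 .$$
On invariant functions $\Delta_g=\eta(\Delta_\sigma+\rho\partial_\rho)$. Since $\frac72x\le\frac1{16}+49x^2$, we get $\Delta_g\psi\ge\eta(\frac1{16}H-50x^2)$. Finally, $\eta H\ge e^\psi$ and $\eta x^2=|\nabla\psi|^2_g$. ∎

### 3.2. Proof of Theorem 1.1

We first show that $H,L\le1$, by the maximum principle of Cheng and Yau [CY]. The functions $\eta H$ and $\eta L$ are energy densities with respect to $g_\Sigma$, so they are smooth across the critical points of $\rho$. Let $\Psi$ be the larger of
$$\eta(H-1)_+^2/H\qquad\text{and}\qquad\eta(L-1)_+^2/L .$$
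Each is continuous, and smooth where it is positive.

By (2.3), the horizontal sections have Gauss curvature $\eta(H+L-2)/8$. Their normal connection $d+\frac12G^{-1}dG$ has curvature $\pm\eta(H-L)/8$. The sections are totally geodesic, so both quantities are components of the curvature tensor of $g$. Thus $\eta(H-1)$ and $\eta(L-1)$ are locally bounded on $M$. As $\eta\to\infty$ at the singular orbits, $\Psi$ extends continuously by zero there.

Suppose $\Psi(o)>0$, and let $d$ be the distance from $o$. By completeness, $(R^2-d^2)^2\Psi$ has a positive maximum on the ball of radius $R$. After possibly exchanging $H$ and $L$, at the maximum point we have $\Psi=e^\psi$ and Lemma 3.2 applies. (At a critical point of $\rho$ this follows by continuity.) The function $\psi+2\log(R^2-d^2)$ has a local maximum there.

Laplacian comparison gives $\Delta_g d^2\le8$, with Calabi's trick [C] at the cut locus. Hence at the maximum
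$$|\nabla\psi|^2\le\frac{16R^2}{(R^2-d^2)^2},\qquad\Delta_g\psi\le\frac{24R^2}{(R^2-d^2)^2}.$$
Lemma 3.2 yields $R^4\Psi(o)\le CR^2$ for an absolute constant $C$. This fails for large $R$, so $H,L\le1$.

Now (2.2) gives
$$|d\mu|\le\frac{|d\zeta|}{2\rho}.\tag{3.1}$$
Thus $\log|\nabla\rho|=-\mu$ has locally bounded gradient in the interior of $\Sigma$, and $\rho$ has no critical points there.

Consider a partial lift under $\zeta$ of a smooth compact path in $\mathbb H$. By (3.1), $\mu$ is bounded along the lift, so the lift has finite length. By completeness it has an endpoint. There $\rho>0$, so the lift continues. Therefore $\zeta$ is a covering of $\mathbb H$, and hence a diffeomorphism onto $\mathbb H$.

Finally, (3.1) gives $e^\mu\le C\rho^{-1/2}$ on Euclidean bounded subsets of $\mathbb H$. So $\zeta^{-1}$ is Hölder continuous on these sets and extends to the closed half-plane. Since $|\nabla\rho|$ is locally bounded, $\zeta$ is continuous on $\Sigma$. The two maps are inverse to each other by density. ∎

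## 4. Harmonic maps of infinite energy

From now on $g$ is a toric instanton. Its fixed points lie at $z_1<\dots<z_N$, and they divide the axis into open rods $I_0,\dots,I_N$ with vectors $v_0,\dots,v_N$. Write $\zeta=re^{i\theta}$ and $s=\log\tan(\theta/2)$.

In this section "Lipschitz" refers to $\sigma$, and "subharmonic" refers to $\mathbb R^3$. The functions $s$ and $\log\rho$ are harmonic off the axis. A subharmonic function extends across any interval of the axis near which it is locally bounded above.

### 4.1. Subharmonic functions

The point $(r,\theta)$ is at $\sigma$-distance $|s|$ from $(r,\pi/2)$, and $s$ is integrable on spheres. So the spherical mean $\bar\phi(r)$ of a Lipschitz function $\phi$ stays within a bounded distance of $\phi(r,\pi/2)$. Moreover, the rescalings $\phi(R\,\cdot)-\bar\phi(R)$ subconverge locally uniformly on $\mathbb H$, in $L^1$ of each sphere, and in $L^1_{\rm loc}$.

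**Lemma 4.1.** *Let $\phi$ be Lipschitz.*

1. *If $\phi$ is subharmonic on a punctured neighbourhood of a point of the axis, it is subharmonic across that point.*
2. *If $\phi$ is subharmonic for large $r$, then $\bar\phi(r)$ has a limit $l\in(-\infty,\infty]$. If $l$ is finite, then $\phi(r,\theta)\to l$ for every $\theta\in(0,\pi)$.*
3. *If $\phi$ is subharmonic on $\mathbb R^3$, then $\phi\le l$.*

*Proof.* (1) Centre the coordinates at the point. The spherical means of $|\phi|$ are $O(|\log r|)$. The sub-mean value inequality gives $\phi_+=o(1/r)$, so the singularity is removable.

(2) The limit exists because $\bar\phi$ is a convex function of $1/r$. Suppose it is finite. Any limit of $\phi(R\,\cdot)$ as $R\to\infty$ is subharmonic on $\mathbb R^3\setminus\{0\}$, with all spherical means equal to $l$. It is therefore harmonic. It is bounded by the mean value property, so it equals $l$.

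(3) If $l$ is finite, the subharmonic function $(\phi-l)_+$ has means tending to zero. ∎

### 4.2. Behaviour at infinity

**Proposition 4.2.** *Orient $\mathfrak t$. There are a number $A\ge0$ and an oriented unimodular basis, with $v_0=(1,0)$ and $[v_N]\neq\infty$, such that one of the following holds for every $\theta\in(0,\pi)$ as $r\to\infty$:*

- *$A=0$, $[v_N]>0$ and $\tau\to\frac12[v_N](1+e^{i\theta})$;*
- *$A>0$ and $d(\tau,iA\rho)\to0$.*

*Proof.* The Hessian of $\beta_v$ is the hyperbolic metric minus $d\beta_v^2$. So the composition of a harmonic map with $\beta_v$ is subharmonic. It is harmonic only if the map takes values in a geodesic ending at $[v]$.

If $v_0\ne\pm v_N$, let $\delta$ be the distance to the geodesic joining $[v_0]$ and $[v_N]$. Then
$$\beta_{v_0}+\beta_{v_N}=2\log\cosh\delta+\text{const},\qquad|\nabla(\beta_{v_N}-\beta_{v_0})|=2/\cosh\delta .\tag{4.1}$$
By (2.4), the functions $\beta_{v_N}(\tau)-s$ and $\beta_{v_0}(\tau)+s$ are subharmonic for large $r$.

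Suppose first that the means of both have finite limits. By Lemma 4.1, any limit of $\tau(R\,\cdot)$ is a harmonic map on which both functions are constant. It therefore lies in the geodesic above and parametrizes it by $s$ plus a fixed constant. A choice of basis gives the first alternative.

In all remaining cases, either $v_0=\pm v_N$, or $\delta(\tau(r,\pi/2))\to\infty$ by (4.1). Put
$$f_j=\beta_{v_j}(\tau)-\log\rho,\qquad j=0,N .$$
This function is subharmonic across $I_j$. Because the Lipschitz constant of $\tau$ is at most $1$, it is *nonincreasing in $\rho$*.

*Step 1: the functions $f_N(R\,\cdot)-f_N(R,\pi/2)$ tend to zero.* Let $f$ be a subsequential limit. By (4.1), or because $f_0=f_N$, it is also the corresponding limit for $f_0$. So it is subharmonic across both half-axes, and by Lemma 4.1 on all of $\mathbb R^3$.

Since $f(r,\pi/2)\le0$ for $r\ge1$, its limit $l$ is finite, and $f\le l$. But $f$ decreases to $l$ along each line $z=\text{const}$. Hence $f$ is constant, and $f=0$.

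*Step 2: $f_N(r,\pi/2)$ converges.* It is monotone, so a lower bound suffices. If $v_0=\pm v_N$, Lemma 4.1(2) provides one.

Otherwise, Step 1 gives $f_j(r,\pi/2)=o(\log r)$ for $j=0,N$. So $\cosh\delta\ge r^{3/4}$ on the sector $|\cos\theta|\le\frac12$ for large $r$. By (4.1), $f_N-f_0=c+O(r^{-3/4})$ on this sector, for a constant $c$. There we define
$$\tilde f=\max\big(f_N-c+r^{-1/2}\cos\theta,\ f_0-r^{-1/2}\cos\theta\big)-9r^{-1/2}.$$
For large $r$, the first entry is the larger near $\cos\theta=\frac12$, and the second near $\cos\theta=-\frac12$. Extend $\tilde f$ to the two polar regions by using these entries.

The functions $r^{-1/2}(\pm\cos\theta-9)$ are subharmonic, so $\tilde f$ is subharmonic for large $r$. Lemma 4.1(2) bounds $\tilde f(r,\pi/2)$ from below, and with it $f_N(r,\pi/2)$.

*Step 3.* Temporarily move $[v_N]$ to $\infty$, and write $\tau(e^t,\pi/2)=x(t)+iy(t)$. By Step 2, $y'/y=-1+\varepsilon(t)$ with $\varepsilon\ge0$ integrable at $+\infty$. The Lipschitz bound gives $|x'|\le y\sqrt{2\varepsilon}$. By Cauchy–Schwarz, $x$ has a limit and $|x(t)-x(\infty)|=o(y(t))$.

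Thus $d(\tau(r,\pi/2),\gamma(\log r))\to0$ for a unit speed geodesic $\gamma$ issuing from $[v_N]$. Translate $\tau(R\,\cdot)$ back along $\gamma$ by $\log R$. By Step 1, every limit of these maps has $\beta_{v_N}-\log\rho$ constant, so it equals $\gamma(\log\rho)$. Hence $d(\tau,\gamma(\log\rho))\to0$ for every $\theta$.

The forward endpoint of $\gamma$ is not $[v_0]$, since $\beta_{v_0}(\tau(r,\pi/2))\to+\infty$. Placing this endpoint at $\infty$ gives the second alternative. ∎

### 4.3. Uniqueness of harmonic maps

**Lemma 4.3.** *Let $\tau,\tau'$ be Lipschitz solutions of (2.1) on $\mathbb H$ that satisfy (2.4) with the same rods and vectors. If $d(\tau,\tau')\to0$ as $r\to\infty$ for every $\theta$, then $\tau=\tau'$.*

*Proof.* The distance is Lipschitz, and subharmonic off the axis. In a unimodular basis beginning with $v_j$,
$$2\cosh d(\tau,\tau')=\operatorname{tr}(G^{-1}G')\le2\rho^{-2}(G_{11}G'_{22}+G_{22}G'_{11}),$$
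so it is locally bounded near $I_j$. By Lemma 4.1 it is subharmonic on $\mathbb R^3$ and at most zero. ∎

## 5. Model maps

Fix $z_1<\dots<z_N$, weights $m_k>0$, constants $A\ge0$ and $c\in\mathbb R$, and an integer $0\le b\le N-1$. Put $r_k=|\zeta-z_k|$ and $w_k=(\zeta-z_k)/r_k$. For a polynomial $P(t)$, let $P_i$ be the coefficient of $t^i$, with $P_{-1}=0$.

On monic complex polynomials of degree $b$, consider the quadratic function
$$\mathcal Q(P)=c+iA\rho-2AP_{b-1}+\sum_km_kw_kP(z_k)^2 .\tag{5.1}$$
Its quadratic part has positive definite imaginary part, so the determinant $\Theta$ of that part is nonzero. Hence $\mathcal Q$ has a unique critical point $P$. The *model map* $\tau$ is the critical value.

For a quadratic function $\mathcal Q(x)=x^TCx+2l^Tx+c_0$, we write
$$\{\mathcal Q\}=\left(\det C,\ \det\begin{pmatrix}C&l\\l^T&c_0\end{pmatrix}\right).$$
For (5.1) this is $\omega:=(\Theta,\Theta\tau)$. It is a real polynomial in $i\rho$ and the $w_k$. On $I_j$ we have $w_k=1$ for $k\le j$ and $w_k=-1$ for $k>j$. So $\omega$ takes a constant real value $\omega_j$ there.

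**Proposition 5.1.** *The model map is a $1$-Lipschitz solution of (2.1), with $y\ge A\rho$. Equation (2.2) is solved by $e^{2\mu}=E:=|\Theta|^2y/\rho$. For this $\mu$, conditions (2.4) and (2.5) hold on $I_j$ with $v=\omega_j$.*

*Proof.* On polynomials of degree at most $b$, define the real positive definite form
$$\Gamma(Q,R)=\sum_k\frac{m_k}{r_k}Q(z_k)R(z_k)+AQ_bR_b,$$
and extend it complex bilinearly. The critical point equation is
$$\sum_km_kw_kP(z_k)Q(z_k)=AQ_{b-1}\qquad(\deg Q<b).\tag{5.2}$$
Equivalently, $\Gamma(P,(\zeta-t)Q)=0$. So there is $\lambda\ne0$ with
$$\Gamma(P,R)=\lambda R(\zeta)\quad\text{for all }R.\tag{5.3}$$
By (5.2), every monic $R$ of degree $b$ satisfies
$$\tau=c+iA\rho-A(P_{b-1}+R_{b-1})+\sum_km_kw_kP(z_k)R(z_k).\tag{5.4}$$
Taking $R=\bar P$ gives $y=\rho h$, where $h=\Gamma(P,\bar P)$ is positive and at least $A$.

Let a dot denote $\partial_{\bar\zeta}$. We have $(w_k)_\zeta=1/(2r_k)$ and $\dot w_k=-w_k^2/(2r_k)$. Differentiating the critical value gives $|\tau_\zeta|,|\dot\tau|\le h/2$, so $\tau$ is 1-Lipschitz. It also gives
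$$2\tau_\zeta=\Gamma(P,P),\qquad\tau_\zeta+\dot\tau=2i\rho\,\dot\Gamma(P,P).\tag{5.5}$$

*Harmonicity.* Differentiating (5.3) gives $\Gamma(\dot P,R)+\dot\Gamma(P,R)=\chi\,\Gamma(P,R)$, where $\chi=\dot\lambda/\lambda$. Taking $R=P$ and $R=\bar P$, we find
$$\tau_{\zeta\bar\zeta}=2\chi\tau_\zeta-\frac{\tau_\zeta+\dot\tau}{4i\rho},\qquad\dot h=\chi h+\overline{\Gamma(P_\zeta,\bar P)}.\tag{5.6}$$
Differentiating (5.2) in $\zeta$ gives $\Gamma((\zeta-t)P_\zeta,Q)=-\frac12\Gamma(P,Q)$. With $Q=\bar P-P$ and (5.3), this becomes
$$4i\rho\,\Gamma(P_\zeta,\bar P)=2\tau_\zeta-h .$$
Differentiating $2i\rho h=\tau-\bar\tau$ gives $2i\rho\dot h=h+\dot\tau-\overline{\tau_\zeta}$. So the second equation in (5.6) yields
$$\chi=\frac1{4i\rho}+\frac{\dot\tau}{2iy},$$
and the first becomes (2.1).

*The conformal factor.* By (5.3), the dual form $\Gamma^{-1}$ pairs the evaluations at $\zeta$ and $\bar\zeta$ to
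$$K=P(\bar\zeta)/\lambda=h/|\lambda|^2 .$$
Pair the basis $1,\dots,t^{b-1},P$ against the basis $(\zeta-t),\dots,(\zeta-t)t^{b-1},1$ using $\Gamma$. The matrix is block triangular, so $\det\Gamma=\pm\lambda\Theta$. Therefore $E=K(\det\Gamma)^2$. Also
$$\dot K/K=P'(\bar\zeta)/P(\bar\zeta)-\dot\Gamma(P,\bar P)/h .$$

The operator $J=\Gamma^{-1}\dot\Gamma$ sends $(\bar\zeta-t)Q$ to $-Q/2$ when $\deg Q<b$. In the basis of powers of $\bar\zeta-t$, we see that $\operatorname{tr}J=(J1)(\bar\zeta)$. Thus
$$\frac{\dot\Gamma(P,\bar P)}h=\frac{(JP)(\bar\zeta)}{P(\bar\zeta)}=\operatorname{tr}J+\frac{P'(\bar\zeta)}{2P(\bar\zeta)} .$$
It follows that $\dot E/E=\dot\Gamma(P,\bar P)/h$.

The polynomial $R=\bar P-2\overline{\tau_\zeta}P/h$ has $\Gamma(\bar P,R)=0$, so $R=(\bar\zeta-t)Q$ for some $Q$. Hence
$$\dot\Gamma(P,R)=-\tfrac12\Gamma(P,Q)=\frac{\Gamma(P,R)}{4i\rho}.$$
Expanding with (5.5) gives
$$\frac{\dot E}E=\frac1{4i\rho}+\frac{\overline{\tau_\zeta}\,\dot\tau}{i\rho h^2},$$
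which is (2.2).

*The rods.* The function $E=K(\det\Gamma)^2$ is positive and smooth up to $I_j$. We have
$$G(v,v)=|\det(v,\omega)|^2/E,\qquad\rho E=\det(\operatorname{Re}\omega,\operatorname{Im}\omega).$$
Changing the sign of $\rho$ conjugates $\omega$. So $\omega=\omega_j+i\rho\xi+O(\rho^2)$ with $\xi$ real, and $E\to\det(\omega_j,\xi)$. This gives $G(\omega_j,\omega_j)=\rho^2E+O(\rho^3)$, and (2.4) and (2.5) follow. ∎

**Remark 5.2.** For $b=0$ we get $\tau=c+iA\rho+\sum m_kw_k$ and $E=A+\sum m_k/r_k$. This is the Gibbons–Hawking ansatz, and $H\equiv1$.

For $A=0$ and $b=N-1$, Lagrange interpolation gives
$$\frac1{\bar\tau-c}=\sum_k \frac{w_k}{m_k\prod_{l\ne k}(z_k-z_l)^2},$$
which is the same ansatz in another basis of $\mathfrak t$. So a model that is not Gibbons–Hawking has $b\ge1$, and has $b\le N-2$ if $A=0$.

## 6. The proof of Theorem 1.2

### 6.1. A finite-dimensional variational problem

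Let $g$ be a toric instanton, normalized as in Proposition 4.2. If $A>0$, reversing the orientation of $\mathfrak t$ changes the sign of $[v_N]$. So in every case we may assume $[v_N]\ge0$. Choose the signs of $v_j=(p_j,q_j)$ so that $\det(v_{j-1},v_j)=1$.

Let $S$ be the symmetric tridiagonal $N\times N$ matrix with ones next to the diagonal and
$$S_{11}=p_1,\qquad S_{jj}=\det(v_{j-2},v_j)\quad(j\ge2).$$
Let $u=e_1$. A subscript $[j]$ denotes truncation to the first $j$ coordinates, and $\Pi_j$ is the projection onto them. The recursion $v_j=S_{jj}v_{j-1}-v_{j-2}$ shows that
$$v_j=\big(\det S_{[j]},\ u_{[j]}^T\operatorname{adj}(S_{[j]})\,u_{[j]}\big).\tag{6.1}$$
In particular $S$ is invertible and $u^TS^{-1}u=[v_N]\ge0$. So the number $b$ of negative eigenvalues of $S$ is at most $N-1$.

Consider positive definite matrices $B$ with $BS^{-1}B=S$. Given one, choose $\Lambda$ lower triangular with positive diagonal and $\Lambda B\Lambda^T=1$. Put $\hat S=\Lambda S\Lambda^T$ and $\hat u=\Lambda u$. Then $\hat S$ is a symmetric orthogonal matrix, and $|\hat u|^2=u^TB^{-1}u$. Evaluating the right side of (6.1) on $(\hat S,\hat u)$ gives
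$$\hat v_j=v_j/\det B_{[j]} .$$

If $A>0$, let $\mathcal X$ be the set of all these $B$. If $A=0$, let $\mathcal X$ be the subset where $\hat S\hat u=\hat u$. This subset is nonempty, since $S^{-1}u$ is then a positive vector for $S$ and lies in a maximal positive subspace. Define
$$\Phi(B)=\sum_{j=1}^{N-1}(z_{j+1}-z_j)\log\det B_{[j]}+\frac{|\hat u|^2}{2A},$$
where the last term is omitted if $A=0$.

**Lemma 6.1.** *$\Phi$ attains its minimum on $\mathcal X$.*

*Proof.* The matrix $\hat S_{[j]}$ and its adjugate have norm at most one. Thus $|\hat v_j|\le1+|\hat u|^2$, that is,
$$\det B_{[j]}\ge|v_j|/(1+|\hat u|^2).$$
It follows that $|\hat u|$ is bounded on each sublevel set of $\Phi$. (If $A=0$ it is constant.) Also $\det B=|\det S|$. So on a sublevel set, all the $\det B_{[j]}$ lie in a compact subset of $(0,\infty)$, and so do the diagonal entries of $\Lambda$.

The first column of $\Lambda$ is $\hat u$. The identity $\Lambda S=\hat S\Lambda^{-T}$ gives
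$$\Lambda e_{j+1}=\hat S\Lambda^{-T}e_j-S_{jj}\Lambda e_j-\Lambda e_{j-1},\qquad e_0=0 .$$
Here $\Lambda^{-T}e_j$ depends only on $\Lambda_{[j]}$. By induction all columns of $\Lambda$ are bounded, so the sublevel sets are compact. ∎

Fix any minimizer $B$. Let $V=\ker(\hat S+1)$, which has dimension $b$. Let $\Pi_-$ and $\Pi_+$ be the orthogonal projections onto $V$ and $V^\perp$. Put $Z=\operatorname{diag}(z_1,\dots,z_N)$ and $a=\Pi_+\hat u/\sqrt2$.

We vary $B$ along $\Lambda^{-1}e^{tX}\Lambda^{-T}$, where $X$ is symmetric and $X\hat S=-\hat SX$. If $A=0$ we also require $X\hat u=0$. Since $\sum(z_{j+1}-z_j)\Pi_j=z_N-Z$ and $\operatorname{tr}X=0$, the derivative of $\Phi$ is
$$-\operatorname{tr}(XZ)-\hat u^TX\hat u/(2A),$$
again without the last term if $A=0$. In both cases its vanishing says that there is $\kappa\in V$ with
$$\hat u=\sqrt2\,(a-A\kappa),\qquad\Pi_+Zx=\langle\kappa,x\rangle\,a\quad(x\in V).\tag{6.2}$$

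**Lemma 6.2.** *There is a vector $n$ with no zero entry such that*
$$V=\{Q(Z)n:\deg Q<b\},\qquad a=\Pi_+Z^bn,\qquad\langle\kappa,Q(Z)n\rangle=Q_{b-1}\quad(\deg Q<b).$$
*In particular, $\kappa\ne0$ if $b\ge1$.*

*Proof.* Since $\hat v_k\neq\pm\hat v_{k-1}$,
$$\text{there is no }k\text{ with }\hat Se_k=\pm e_k\text{ and }\hat u_k=0.\tag{6.3}$$
If $b=0$, take $n=a$. Now let $1\le b\le N-1$.

If $a$ or $\kappa$ vanished, then $V$ and $V^\perp$ would be $Z$-invariant, hence spanned by coordinate vectors, and $\hat u$ would lie in one of them. This contradicts (6.3). Likewise, $e_k\in V$ would give $\kappa_k=a_k=0$ and contradict (6.3). So $V$ contains no nonzero $Z$-invariant subspace.

Put $V_i=\{x:x,Zx,\dots,Z^ix\in V\}$. By (6.2), $V_{i+1}$ is cut out of $V_i$ by the single equation $\langle\kappa,Z^ix\rangle=0$. If $V_{i+1}=V_i$, this space is $Z$-invariant and so is zero. Hence $\dim V_i=b-i$ for $i\le b$.

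Choose $n\in V_{b-1}$ with $\langle\kappa,Z^{b-1}n\rangle=1$. Then $n,\dots,Z^{b-1}n$ is a basis of $V$, and the three identities follow. If $n_k=0$, then $e_k$ is orthogonal to $V$ and to $a$, contradicting (6.3). ∎

### 6.2. Identification of the metric

**Proposition 6.3.** *Let $B$ be any minimizer of $\Phi$, and put $m_k=n_k^2$. The harmonic map of $g$ is the model with data $(z_k,m_k,A,b)$, where $c$ is fixed by $[\omega_0]=0$. Moreover*
$$\det B_{[j]}=1\qquad(1\le j\le N).\tag{6.4}$$

*Proof.* Monic polynomials of degree $b$ correspond to vectors $P(Z)n=a+x$ with $x\in V$. The difference $P_{b-1}-\langle\kappa,x\rangle$ is constant. On $I_j$ we have $\operatorname{diag}(w_k)=2\Pi_j-1$. So for a suitable $c$, independent of $j$, the function (5.1) restricts on $I_j$ to
$$\mathcal Q_j(x)=2|\Pi_j(a+x)|^2-|x+A\kappa|^2 .$$

On $V\oplus\mathbb R^j$, consider
$$4\langle x',a+x\rangle-2|x'|^2-|x+A\kappa|^2 .$$
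Taking the critical value in $x'$ returns $\mathcal Q_j$. Taking it in $x$ returns $2\sqrt2\langle x',\hat u\rangle-2\langle\hat Sx',x'\rangle$. The Schur complement formula therefore gives $\{\mathcal Q_j\}=(-1)^b\hat v_j$ in an orthonormal basis of $V$. Hence
$$\omega_j=C_0\,v_j/\det B_{[j]}\qquad(0\le j\le N),\tag{6.5}$$
where $C_0\ne0$ and $\det B_{[0]}=1$.

Let $r\to\infty$ with $\theta$ fixed, so that $w_k\to e^{i\theta}$. If $A>0$, the model is $iA\rho+O(1)$. If $A=0$, it tends to $c+|a|^2e^{i\theta}$. In that case $c-|a|^2=[\omega_0]=0$ and $c+|a|^2=[\omega_N]=[v_N]$. So the model has the asymptotics of Proposition 4.2. By Proposition 5.1 and Lemma 4.3, it is the harmonic map of $g$.

By (2.2), the conformal factor of $g$ is $e^{2\mu}=C_1E$ for a constant $C_1>0$. Comparing (2.5) for $g$ with Proposition 5.1 gives $v_j=\pm\sqrt{C_1}\,\omega_j$. By (6.5), $\det B_{[j]}$ is independent of $j$, and so it equals $1$. ∎

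We record two consequences.

First, if $A>0$, then $(0,1)$ has squared length $\rho/y\le1/A$. As $\det G=\rho^2$ is unbounded, $\mathfrak k(g)=\mathbb R(0,1)$. If $A=0$, then $\tau$ converges along rays, so $\mathfrak k(g)=0$.

Second, (6.4) gives
$$|p_N|=|\det S|=\det B=1 .\tag{6.6}$$

### 6.3. The proof of Theorem 1.2

We use only that $g$ and $g'$ have the same rod vectors. Objects associated with $g'$ carry a prime.

*Case 1: $\mathfrak k(g)=\mathfrak k(g')\ne0$.* The normalized basis is determined by $v_0$, this line and the orientation. So we may use the same basis for both metrics, and then $S=S'$. Multiplying a metric by $\lambda$ multiplies $\zeta$ by $\lambda$ and divides $A$ by $\lambda$. We rescale so that $A'=A$.

Let $B$ and $B'$ minimize $\Phi$ and $\Phi'$. By (6.4), the two functions agree at $B$ and at $B'$. Therefore
$$\Phi(B)\le\Phi(B')=\Phi'(B')\le\Phi'(B)=\Phi(B),$$
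and $B$ minimizes both. By (6.2), $(Z'-Z)V\subset V$.

*Case 2: $\mathfrak k(g)=0$.* Now $v_0\ne\pm v_N$. Orient $\mathfrak t$ as required for $g'$; either orientation is allowed for $g$. In both normalized bases we have $q_N=\det(v_0,v_N)$, $q_N/p_N>0$ and $|p_N|=1$. So the bases coincide, and $S=S'$.

Let $B$ and $B'$ be minimizers, and suppose $A'>0$. For every point of $\mathcal X'$ we have
$$|\hat u|^2\ge\langle\hat S\hat u,\hat u\rangle=u^TS^{-1}u,$$
with equality at $B$. So (6.4) gives $\Phi'(B)\le\Phi'(B')$, and $B$ minimizes $\Phi'$. Since $\hat u\perp V$ at $B$, equation (6.2) forces $\kappa'=0$. By Lemma 6.2 we get $b=0$, so $g$ is Gibbons–Hawking, contrary to assumption.

Thus $A'=0$. As in Case 1, $B$ minimizes both functions. By (6.2), $Z'V\subset V+\mathbb Ra$.

*Conclusion.* Put $\epsilon=0$ in Case 1 and $\epsilon=1$ in Case 2. By Remark 5.2, $b\ge1$ and $b+\epsilon\le N-1$. The diagonal matrix $Y=Z'-Z$ maps $V$ into $\{R(Z)n:\deg R<b+\epsilon\}$.

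Apply this to $n$, whose entries are nonzero. We find $Y=\phi(Z)$ for a polynomial $\phi$ of degree less than $b+\epsilon$. Suppose $\deg\phi>\epsilon$. Then $Q=t^{b+\epsilon-\deg\phi}$ has degree less than $b$. So $\phi Q$, which has degree $b+\epsilon\le N-1$, agrees at $z_1,\dots,z_N$ with a polynomial of lower degree. This is impossible.

Hence $Z'$ is a translate of $Z$ in Case 1, and an increasing affine function of $Z$ in Case 2. After translating $z'$, and rescaling $g'$ in Case 2, we have $Z'=Z$.

Lemma 4.3 gives $\tau'=\tau$, and then (2.2) and (2.5) give $\mu'=\mu$. The metrics are equivariantly isometric on the union of the free orbits. Its complement has codimension two, so the isometry extends to the completions. ∎

## 7. Finiteness

*Proof of Theorem 1.3.* Write $g$ as a model. By (6.4) and (6.5), $\omega_j=C_0v_j$ for all $j$. Set $\rho=0$ in (5.1), treat the $w_l$ as independent variables, and put $\Theta_k=\Theta P(z_k)$.

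Let $C$ be the bilinear form of the quadratic part of (5.1). Let $U$ be multiplication by $t$ modulo $P$, so that $UQ=tQ-Q_{b-1}P$. For $Q,R$ of degree less than $b$, equation (5.2) gives
$$C\big(R,(z_k-U)Q\big)=\sum_lx_lR(z_l)Q(z_l)+AR_{b-1}Q_{b-1},\qquad x_l=m_lw_l(z_k-z_l).$$
The characteristic polynomial of $U$ is $P$. Taking determinants and applying Cauchy–Binet,
$$\Theta_k=\sum_{|I|=b}W_I^2\prod_{l\in I}x_l+A\sum_{|I|=b-1}W_I^2\prod_{l\in I}x_l .\tag{7.1}$$
Here $I$ runs over subsets of $\{1,\dots,N\}\setminus\{k\}$, and $W_I$ is the Vandermonde determinant of $(z_l)_{l\in I}$.

Let $\Theta_k(j)$ be the value on the rod $I_j$. For $j=k-1$ and $j=k$, all $x_l$ with $l\neq k$ are positive. So for every $j$,
$$|\Theta_k(j)|\le\Theta_k(k-1)=\Theta_k(k).\tag{7.2}$$
For $j=k-2$, exactly one of these $x_l$ is negative. By Remark 5.2, the sum (7.1) contains terms with this factor and terms without it. So (7.2) is strict when $j=k-2$.

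Apply (5.4) to two choices of the variables $w_l$, using in each the critical polynomial of the other as $R$. Subtracting and clearing denominators gives a polynomial identity. It specializes to
$$\det(\omega_i,\omega_j)=2\sum_{i<k\le j}m_k\,\Theta_k(i)\,\Theta_k(j).$$
For adjacent rods this says $2m_k\Theta_k(k)^2=C_0^2$. By (7.2), each term on the right has absolute value at most $C_0^2$, and the term $k=i+2$ is strictly smaller. Hence $|\det(v_i,v_j)|<j-i$ for $j\ge i+2$.

In particular $v_{j-1}+v_{j+1}\in\{0,\pm v_j\}$. Once $v_0$ and $v_1$ are fixed, this leaves at most $3^{N-1}$ sequences.

If $v_0\ne\pm v_N$, then (6.6) shows that $\mathfrak k(g)$ is $0$, $\mathbb R(v_0+v_N)$ or $\mathbb R(v_0-v_N)$. By Theorem 1.2, each possibility gives at most one metric up to scale, and the first excludes the other two. If $v_0=\pm v_N$, then $A>0$, and Theorem 1.2 gives at most one metric up to scale for each twist. ∎
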